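\documentclass{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[round]{natbib}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\R}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\cU}{\mathcal U}
\newcommand{\cD}{\mathcal D}
\newcommand{\cT}{\mathcal T}
\newcommand{\cA}{\mathcal A}
\newcommand{\cX}{\mathcal X}
\newcommand{\eps}{\varepsilon}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\allowdisplaybreaks

\title{Fast-forwarding gradient descent\\ in arbitrarily non-convex landscapes}
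\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Guarantees of acceleration in non-convex optimization either assume a benign geometry or promise only some stationary point, which may be worse than the one gradient descent finds. We show that gradient descent can be accelerated without any geometric assumption and without changing its path. For an analytic objective which is bounded below, $T$ steps of gradient descent can be reproduced, with an error of at most $\delta$ per step, from $O(T^{7/8}\log^6(T/\delta))$ gradient evaluations. The algorithm is deterministic and the bound is dimension-free. If gradient descent amplifies perturbations at most polynomially, the exact iterates are recovered to any polynomial accuracy at this cost. The result covers full-batch training of neural networks of any depth and width with analytic activations and weight decay. We also prove that the exponent $7/8$ is optimal among deterministic first order methods, even if only the last iterate of a stable trajectory is requested.
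\end{abstract}

\section{Introduction}

Training a neural network is not only a matter of making the loss small. The landscape has saddle points, plateaus and curved manifolds of minimizers, and what the network learns depends on the path which the optimizer takes through it. Much of what is rigorously known about this path concerns gradient descent. One would like a method which is provably faster and gives up none of this knowledge.

\citet{gupta} prove that the method of \citet{nesterov} is faster than gradient descent when the non-convexity is benign, in the sense that the negative gradient aims at the closest minimizer. They also identify two obstacles. In deep learning, hypotheses of this kind can only be justified close to the minimizers. Moreover, the minimizer which a momentum method selects depends strongly on the parameters of the method.

This article addresses both obstacles by asking how many gradient evaluations are needed to compute the first $T$ iterates of gradient descent itself. Each iterate is defined through the gradient at the previous one, so one may expect the answer $T$. We show that for analytic objectives the answer is $T^{7/8}$, up to logarithmic factors, however non-convex the landscape is.

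We first discuss related results. Section \ref{sec setting} contains the assumptions and Section \ref{sec results} the theorems. All proofs are given in the appendices.

\subsection{Previous work}

One line of research obtains acceleration from geometry. Accelerated rates hold under quasar-convexity \citep{hinder}, under aiming conditions \citep{gupta,hermant} and for sufficiently overparametrized networks \citep{liao}. The Polyak-{\L}ojasiewicz (PL) condition yields acceleration asymptotically, close to the minimizers \citep{kassing,feng}. It does not yield global acceleration if the gradient is merely Lipschitz-continuous \citep{yue}.

A second line obtains acceleration from smoothness. Gradient descent finds a point with $\|\nabla f\|\le\eps$ in $O(\eps^{-2})$ steps, which is optimal for Lipschitz-continuous gradients \citep{carmonlower}. If the second or third derivative is Lipschitz-continuous, then $\tilde O(\eps^{-7/4})$ or $\tilde O(\eps^{-5/3})$ gradients suffice \citep{guilty}, and these exponents are sharp \citep{zhou}. These guarantees do not compare the loss or the location of the output with those reached by gradient descent.

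For convex quadratic objectives, $T$ steps can be reproduced from $\tilde O(\sqrt T)$ gradients by Chebyshev approximation \citep{sachdeva}. This fact also underlies quantum fast-forwarding \citep{apers}, from which we borrow the term; see \citet{pagliana} for the implicit regularization of accelerated methods in linear least squares. \citet{eftekhari} apply Chebyshev integrators to the gradient flow, with guarantees for strongly convex quadratics and small perturbations of them. We are not aware of a sublinear bound for following gradient descent on a general non-convex objective.

Our proofs use several known ideas. The upper bound combines the variation of constants formula of exponential integrators \citep{hochbruck}, Picard iteration with polynomial collocation \citep{lee} and geometric meshes in time \citep{schwab}. It treats negative curvature in the `convex until proven guilty' manner of \citet{guilty}, with the two-trajectory argument of \citet{jin}. The lower bound uses a frequency doubling chain in the spirit of Nesterov's Chebyshev-Rosenbrock function \citep[see][]{overton}, stabilization by vibration \citep{meerkov} and the resisting oracle of \citet{nemirovski}.

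\subsection{Our contribution}

Theorem \ref{thm upper} gives an algorithm which produces $T$ steps of gradient descent, up to an error $\delta$ in each step, from $\tilde O(T^{7/8})$ gradients. The cost depends only polylogarithmically on $\delta$. Any guarantee for gradient descent which tolerates tiny rounding errors is therefore inherited with a polynomial speed-up, whether it concerns the training loss, the learned features or the implicit bias. Corollary \ref{cor forward} converts this into an approximation of the exact iterates.

Theorem \ref{thm lower} shows that the exponent $7/8$ cannot be improved by a deterministic method. This does not follow from lower bounds for stationary points. On our class, the worst-case stationarity guarantee of $T$ gradient steps can be matched with $\tilde O(T^{5/6})$ gradients \citep{guilty}, so following gradient descent is strictly harder.

\section{Setting}\label{sec setting}

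\subsection{Assumptions}\label{sec assumptions}

We consider gradient descent $x_{k+1}=x_k-\eta\nabla f(x_k)$ for a $C^\infty$-function $f:\R^d\to\R$. Derivatives are measured in the operator norm of multilinear forms. We assume the following.
\begin{enumerate}
\item The initial point $x_0$ lies in the sub-level set $\cU=\{f<\alpha\}$, where $\alpha\in\R\cup\{\infty\}$.
\item There are $L,R>0$ such that
\begin{equation}\label{eq analytic}
\|D^{q+1}f(x)\|\le q!\,L\,R^{1-q}\qquad\text{for all $q\ge1$ and all $x$ with }\dist(x,\cU)\le R.
\end{equation}
\item The step size satisfies $0<\eta\le 1/L$.
\end{enumerate}
Thus $L$ is the usual smoothness constant and $R$ is a radius of analyticity. We assume nothing about critical points or minimizers, and the Hessian may have eigenvalues anywhere in $[-L,L]$. As is usual in oracle complexity, arithmetic is exact and we count gradient evaluations.

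\begin{definition}
A sequence $y_0,\dots,y_T$ is a \emph{$\delta$-orbit} of length $T$ if
\[
\|y_{k+1}-y_k+\eta\nabla f(y_k)\|\le\delta\qquad\text{for all }k<T.
\]
Its \emph{sensitivity} is $S=\max_{0\le j\le k\le T}\|A_{k-1}\cdots A_j\|\ge1$, where $A_i=I-\eta D^2f(y_i)$.
\end{definition}

Gradient descent in finite precision also produces a $\delta$-orbit rather than the exact orbit.

\subsection{Simple examples}

Two examples explain the form of our results.

\begin{example}
Some smoothness beyond a Lipschitz-continuous gradient is needed. Let $L=\eta=1$ and $f(x_0)-\inf f\le1$. By the usual descent inequality, the shortest step of a $T^{-1}$-orbit of length $T$ starts at a point with $\|\nabla f\|=O(T^{-1/2})$. If only the gradient is known to be Lipschitz-continuous, finding such a point takes $\Omega(T)$ evaluations \citep{carmonlower}.
\end{example}

\begin{example}\label{ex exact}
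The exact orbit cannot be fast-forwarded if its sensitivity is exponential. Let $\Xi\subseteq[0,1]$ be the grid of spacing $1/(4T^2)$ and let $f(x)=\frac12\sum_{\xi\in\Xi\cup\{-1\}}\xi\,x(\xi)^2$ with $\eta=1$. Start from $x_0(\xi)=1/|\Xi|$ on $\Xi$ and $x_0(-1)=2^{-T}$. Then $x_T(-1)=1$. After $N\le T$ queries, the resisting oracle of Appendix \ref{app lower} confines a deterministic method to points $p(\xi)x_0(\xi)$, where $p$ is a polynomial of degree at most $N$. If such a point is within $1/2$ of $x_T$, then $p(-1)\ge2^{T-1}$, while $|p|=O(T^2)$ on $[0,1]$ by Markov's inequality. Chebyshev's bound $|p(-1)|\le6^N\max_{[0,1]}|p|$ forces $N=\Omega(T)$.
\end{example}

\subsection{Connection to deep learning}

A real analytic function satisfies $\|D^qf\|\le C^{q+1}q!$ on every compact set. Hence \eqref{eq analytic} holds for some $L,R$ whenever $f$ is real analytic and $\cU$ is bounded. Consider a network built from affine layers, activations such as tanh, softplus or GELU, and softmax attention. Its squared or cross-entropy loss on a finite data set is analytic and non-negative. With weight decay, all sub-level sets are bounded. Our assumptions then hold for every depth, width, data set and initialization, with constants $L,R$ which depend on these. They hold throughout training, including the passage of saddle points.

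\section{Main Contributions}\label{sec results}

\subsection{Fast-forwarding gradient descent}

\begin{theorem}[Upper bound]\label{thm upper}
There are an absolute constant $C$ and a deterministic algorithm with the following property. Let the assumptions of Section \ref{sec assumptions} hold, let $T\ge1$, and let $0<\delta\le R$ satisfy $\delta^2\le\eta(\alpha-f(x_0))$. Given $x_0,\eta,R,T,\delta$, the algorithm returns a $\delta$-orbit $y_0=x_0,y_1,\dots,y_T$ after at most
\[
C\,\log^6\!\left(\frac{2TR}\delta\right)\left(T^{1/2}+T^{7/8}\left(\frac{\eta\Delta}{R^2}\right)^{1/8}\right)
\]
evaluations of $\nabla f$, where $\Delta=\max\{f(x_0)-f(y_T),0\}\le f(x_0)-\inf f$.
\end{theorem}

The proof is given in Appendix \ref{app upper}. To explain it, let $\eta=R=1$ and ignore logarithms. While an orbit stays in a ball of radius $1/h$, the Hessian varies too little to matter over $h$ steps, and the non-linearity can be treated by Picard iteration. We show that such an orbit is analytic in the discrete time variable, uniformly in the spectrum of the Hessian. The non-linearity therefore needs to be evaluated at only polylogarithmically many times. Each value is propagated by the Chebyshev recursion, which is a momentum iteration, at a cost of $\sqrt h$ gradients. If the recursion detects negative curvature, we use it to leave the ball by means of a perturbation smaller than $\delta$.

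Thus $\sqrt h$ gradients buy either $h$ steps or an exit from the ball. An exit decreases $f$ by $h^{-3}$, so the total cost is $\sqrt h\,(T/h+h^3\Delta)$. The choice $h=(T/\Delta)^{1/4}$ gives the theorem. The algorithm finds this scale without knowing $\Delta$.

\begin{corollary}[Exact iterates]\label{cor forward}
Assume in addition that the exact orbit $x_0,\dots,x_T$ has sensitivity at most $S$. If $\eps\le R$ and $\delta\le\eps/(8S^2T^2)$, then the output satisfies $\|y_k-x_k\|\le\eps$ for all $k\le T$.
\end{corollary}

The cost depends on $S/\eps$ only through its logarithm. For fixed $\eta,R$ and bounded $\Delta$, it is $\tilde O(T^{7/8})$ if $S/\eps$ is polynomial in $T$. It remains sublinear up to $S/\eps=\exp(T^c)$ for any $c<1/48$. By Example \ref{ex exact}, some restriction on $S$ is necessary.

\begin{remark}
Close to the minimizers of a benign landscape, the speed-up is quadratic. Suppose that $\|\nabla f\|^2\ge2\mu(f-\inf f)$ on $\cU$, which is implied by the strong aiming condition of \citet{gupta}. Let $\eta=1/L$, $\kappa=L/\mu$ and $\Delta_0=f(x_0)-\inf f$. Gradient descent converges in $\tilde O(\kappa)$ steps. Theorem \ref{thm upper} reproduces these steps from
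$\tilde O\big(\kappa^{1/2}+\kappa^{7/8}(\Delta_0/LR^2)^{1/8}\big)$
gradients. This is $\tilde O(\sqrt\kappa)$ as soon as $\Delta_0\le LR^2\kappa^{-3}$, whatever the shape of the set of minimizers.
\end{remark}

\begin{remark}
The savings are not offset by linear algebra in $\R^d$. The algorithm represents the orbit through linear combinations of Chebyshev iterates. Computing $y_T$ takes $O(\log^2(2TR/\delta))$ vector operations per gradient evaluation, together with scalar computations whose cost does not depend on $d$.
\end{remark}

\subsection{Optimality of the exponent}

\begin{theorem}[Lower bound]\label{thm lower}
For every sufficiently large $T$ there is a dimension $d=O(T^2)$ with the following property. Consider a deterministic algorithm which evaluates $f$ and $\nabla f$ at no more than $T^{7/8}/\log^{11}T$ points and returns a point of $\R^d$. Then there is $f:\R^d\to\R$ such that, with $x_0=0$ and $\eta=1$,
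\begin{enumerate}
\item \eqref{eq analytic} holds on all of $\R^d$ with $L=R=1$, and $f(x_0)-\inf f\le1$;
\item the exact orbit $x_0,\dots,x_T$ has sensitivity at most $T^3$;
\item the output has distance more than $T^{-23}$ from $x_T$, and indeed from the last point of every $T^{-30}$-orbit of length $T$ starting at $x_0$.
\end{enumerate}
\end{theorem}

Both Theorem \ref{thm upper} and Corollary \ref{cor forward} are therefore optimal in $T$ up to logarithms.

The proof is given in Appendix \ref{app lower}. A hard orbit has to change direction every $T^{1/4}$ steps, hence on the length scale $T^{-1/4}$. On this scale an analytic function is essentially a cubic polynomial, and a cubic polynomial cannot have two strict local minimizers. We therefore do not use a chain of small potential wells. Instead, a slow rotation drives a gear train of $O(\log T)$ wheels, each twice as fast and half as large as the previous one. We stabilize the train by auxiliary variables which are vibrated by its own fastest wheel. The same wheel drives a conveyor which reveals about $T^{-1/8}$ new directions per step.

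\section{Conclusion}

On analytic landscapes, the deterministic gradient complexity of following $T$ steps of gradient descent is $T^{7/8}$ up to logarithms. Benign geometry is not needed for a polynomial speed-up, and the speed-up need not change which solution is found.

The algorithm uses momentum iterations as subroutines, but it is not Nesterov's scheme. We have not optimized the logarithmic factors and make no claim of practical efficiency. Our results concern exact gradients and step sizes $\eta\le1/L$. Stochastic gradients, larger step sizes and a lower bound for randomized algorithms remain open.

\appendix

\section{Proof of Corollary \ref{cor forward}: Elementary properties of $\delta$-orbits}

Replacing $f(x)$ by $\eta R^{-2}f(Rx)$ and $\delta$ by $\delta/R$, we assume in all appendices that
\[
\eta=R=1,\qquad \|D^{q+1}f(x)\|\le q!\quad\text{for }q\ge1,\ \dist(x,\cU)\le1.
\]
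The letters $C,c$ and the $O$-notation refer to positive absolute constants.

\begin{lemma}\label{lem descent}
A $\delta$-orbit of length $n$ with $f(y_0)+n\delta^2/2<\alpha$ lies in $\cU$ and satisfies
\[
f(y_{k+1})\le f(y_k)-\tfrac12\|\nabla f(y_k)\|^2+\tfrac12\delta^2.
\]
\end{lemma}

\begin{proof}
We use induction on $k$. Let $g=\nabla f(y_k)$ and $v=y_{k+1}-y_k$. If $t\le1$ and $y_k+[0,t)v\subseteq\cU$, then
\[
f(y_k+tv)\le f(y_k)+t\big(\langle g,v\rangle+\tfrac12\|v\|^2\big)=f(y_k)+\tfrac t2\big(\|v+g\|^2-\|g\|^2\big)<\alpha.
\]
So the segment never reaches the boundary of $\cU$, and we may take $t=1$.
\end{proof}

\begin{lemma}\label{lem shadow}
Let $x^\circ$ and $y$ be $\delta$-orbits of length $T$, where $x^\circ$ lies in $\cU$ and has sensitivity at most $S$. Put $u_k=y_k-x^\circ_k$ and $A_k=I-D^2f(x_k^\circ)$. If $\rho:=2S(\|u_0\|+2T\delta)\le1/(2ST)$, then for all $k\le T$
\[
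\|u_k\|\le\rho,\qquad \|u_k-A_{k-1}\cdots A_0u_0\|\le ST(\rho^2+2\delta).
\]
\end{lemma}

\begin{proof}
If $\|u_j\|\le\rho$ for all $j<k$, then $\|u_{j+1}-A_ju_j\|\le\rho^2+2\delta$ for these $j$. Variation of constants gives the second bound at $k$. It implies $\|u_k\|\le\rho/2+ST\rho^2\le\rho$, which closes the induction.
\end{proof}

Corollary \ref{cor forward} is the case where $x^\circ$ is the exact orbit and $u_0=0$, since then $\rho=4ST\delta\le\eps/(2ST)$.

\section{Proof of Theorem \ref{thm upper}: The algorithm}\label{app upper}

We set
\[
\ell=\lceil C_0\log(2T/\delta)\rceil,\qquad \sigma=2^{-\ell/4},\qquad \eps=2^{-\ell/2}.
\]
The constant $C_0$ is chosen last. We take it so large that each of the finitely many fixed polynomials in $T,\ell,1/\delta$ which occur below is at most $2^{\ell/8}$.

A \emph{base point} is a point $x$ with $\dist(x,\cU)\le1/2$. At a base point we write $g=\nabla f(x)$, $H=D^2f(x)$ and $A=I-H$, so that $0\preceq A\preceq2I$. A \emph{scale} is an integer $h\in[1,T]$. A \emph{witness} at scale $h$ is a unit vector $w$ with $\langle w,Hw\rangle\le-1/(2h)$.

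\subsection{The linearized dynamics}

\begin{lemma}\label{lem powers}
For each base point and scale $h$ there is a spectral projection $P$ of $A$ with $0\preceq AP\preceq e^{2/h}I$ and the following property. Given $v\in\R^d$, we can compute from $O(\ell\sqrt h)$ gradients either a witness at scale $h$, or vectors $v^{[0]},\dots,v^{[h]}$. In the second case
\[
\|v^{[k]}-A^kPv\|\le2^{-\ell}\|v\|\quad\text{for all }k\le h,\qquad\|v-Pv\|\le2^{-\ell}\|v\|.
\]
\end{lemma}

\begin{proof}
We may assume that $\|v\|=1$. Let $\theta=h^{-1/2}$, $B=A/(1+1/h)$ and $q=\lceil\ell\sqrt h\rceil$. Let $P$ be the spectral projection of $B$ onto $[0,\cosh\theta]$. The bound on $AP$ follows from $\cosh\theta\le e^{1/(2h)}$.

Let $\cT_j$ be the Chebyshev polynomials. We compute $\cT_j(B)v$ for $j\le2q$ by the recursion $\cT_{j+1}(B)v=2B\cT_j(B)v-\cT_{j-1}(B)v$. Each product with $H$ is replaced by a difference quotient, using
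\begin{equation}\label{eq fd}
\big\|t^{-1}\big(\nabla f(x+tu)-g\big)-Hu\big\|\le t\|u\|^2\qquad\text{for }t>0,\ t\|u\|\le\tfrac12.
\end{equation}
Errors grow by at most a factor $5$ per step, so we can choose $t$ such that all these vectors are computed to within $2^{-\ell}/6$.

Suppose that the computed value of $\cT_{2q}(B)v$ has norm larger than $4h$, and let $w$ be its normalization. Since $|\cT_{2q}|\le1$ on $[0,1]$, the component of $w$ in the spectral subspace $\{B\le1\}=\{H\ge-1/h\}$ has norm at most $1/(2h)$. Hence $\langle w,Hw\rangle\le-\frac1h+\frac2{4h^2}\le-\frac1{2h}$, and we return $w$.

Otherwise $\|\cT_{2q}(B)v\|\le5h$. For the simple random walk $Z_k$ we have $t^k=\E\,\cT_{|Z_k|}(t)$, by the Chebyshev recursion. Let $p_k(t)=\E[\cT_{|Z_k|}(t)1_{|Z_k|\le q}]$. On $[0,\cosh\theta]$ we have $|\cT_j|\le e^{j\theta}$, so for $k\le h$
\[
|t^k-p_k(t)|\le e^{-q\theta}\,\E e^{2\theta|Z_k|}\le2e^{-\ell}\cosh(2\theta)^k\le2e^2e^{-\ell}.
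\]
For $t>\cosh\theta$ we have $\max\{1,|p_k(t)|\}\le\cT_q(t)\le2e^{-\ell}\cT_{2q}(t)$, because $\cT_{2q}\ge\cT_q^2$ and $\cT_q\ge e^{q\theta}/2$ there. Thus $(I-P)v$ and $p_k(B)(I-P)v$ have norm at most $10he^{-\ell}$. We let $v^{[k]}$ be the computed value of $(1+1/h)^kp_k(B)v$. Its distance from $A^kPv$ is at most $e\,2^{-\ell}/6+Che^{-\ell}\le2^{-\ell}$.
\end{proof}

\subsection{Analyticity in discrete time}

Consider sequences $u=(u_0,\dots,u_n)$ in a finite-dimensional normed space, where $1\le n\le T$. Write $\partial u_k=u_k-u_{k-1}$ and define
\[
(\cD_mu)_k=\binom km\partial^mu_k,\qquad \tn u=\sum_{m=0}^n2^{-m}\max_k\|(\cD_mu)_k\|,
\]
with $(\cD_mu)_k=0$ for $k<m$. The operator $\cD_m$ is a discrete version of $t^m\partial_t^m/m!$. The next lemma is a discrete counterpart of proving analyticity by dilating time \citep{angenent}.

\begin{lemma}\label{lem algebra}
Let $uv$ denote any bilinear product of norm at most one, and let $(u*v)_k=\sum_{j<k}u_{k-1-j}v_j$. Then $\tn{uv}\le\tn u\,\tn v$ and $\tn{u*v}\le\frac32n\,\tn u\,\tn v$.
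\end{lemma}

\begin{proof}
The discrete Leibniz rule is $\partial^m(uv)_k=\sum_j\binom mj\partial^ju_k\,\partial^{m-j}v_{k-j}$. Since $\binom km\binom mj=\binom kj\binom{k-j}{m-j}$, it gives $\cD_m(uv)_k=\sum_j(\cD_ju)_k(\cD_{m-j}v)_{k-j}$ for $k\ge m$. This proves the first bound.

The sequences $e_a(k)=\binom ka$ span all scalar sequences. They satisfy $\cD_me_a=\binom ame_a$ and $e_a*e_b=e_{a+b+1}$. By Pascal's and Vandermonde's identities and bilinearity,
\[
\cD_m(u*v)=\sum_{i+j=m}\cD_iu*\cD_jv+\sum_{i+j=m-1}\cD_iu*\cD_jv.
\]
Each convolution has at most $n$ terms, which proves the second bound.
\end{proof}

\begin{lemma}\label{lem interpolation}
There are $O(\ell^2)$ nodes $t_i\in\{0,\dots,n\}$ and real weights $\phi_i(k)$, depending only on $n$ and $\ell$, such that for all $k\le n$ and all $u$
\[
\sum_i|\phi_i(k)|\le\ell,\qquad\Big\|u_k-\sum_i\phi_i(k)u_{t_i}\Big\|\le2^{-\ell}\tn u.
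\]
\end{lemma}

\begin{proof}
Partition $\{0,\dots,n\}$ into $O(\ell)$ blocks $\{a,\dots,b\}$ with $b=\min\{n,\lfloor5a/4\rfloor\}$. In a block with at most $\ell$ elements, every element is a node. In a larger block, choose $\ell$ nodes $t_1,\dots,t_\ell$ which maximize the modulus of the Vandermonde determinant, and use their Lagrange polynomials as weights. By maximality, each weight has modulus at most one on the block.

At a point $k$ of the block which is not a node, the interpolation error is $u[t_1,\dots,t_\ell,k]\prod_i(k-t_i)$, where the bracket is a divided difference. For $s_0<\dots<s_\ell$ and a further point $s\in(s_0,s_\ell)$ we have
\[
u[s_0,\dots,s_\ell]=\frac{s-s_0}{s_\ell-s_0}\,u[s_0,\dots,s_{\ell-1},s]+\frac{s_\ell-s}{s_\ell-s_0}\,u[s,s_1,\dots,s_\ell].
\]
By induction on $s_\ell-s_0$, our divided difference is a convex combination of those on consecutive integers. These are $\partial^\ell u_j/\ell!$ with $a+\ell\le j\le b$, and they have norm at most $2^\ell\tn u/(j(j-1)\cdots(j-\ell+1))\le(2/a)^\ell\tn u$. Finally, $\prod_i|k-t_i|\le(a/4)^\ell$.
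\end{proof}

\subsection{One window}

\begin{lemma}\label{lem window}
There is an absolute constant $c_0>0$ with the following property. Given a base point $x$, a scale $h$ and a radius $r\in[2^{-\ell/8},c_0/(\ell h)]$, we can compute from $O(\ell^4\sqrt h)$ gradients one of the following:
\begin{enumerate}
\item an \emph{exit}, that is, an $\eps$-orbit from $x$ of length at most $h$ which ends at distance at least $r$ from $x$;
\item a \emph{stay}, that is, an $\eps$-orbit from $x$ of length $h$ which remains within distance $200r$ of $x$;
\item a witness at scale $h$. This does not occur if $h=1$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $\|g\|\ge r$ or $h=1$, one exact gradient step is an exit or a stay. So let $\|g\|<r$ and $h\ge2$. If any application of Lemma \ref{lem powers} below yields a witness, we return it. We assume that this does not happen.

{\bf Step 1. The length of the window.} Let $\cA_k=A^kP$ and $\zeta_k=-\sum_{j<k}A^jPg$. Lemma \ref{lem powers} gives approximations $\hat\zeta_k$ with error at most $r/4$. If $\|\hat\zeta_h\|<3r$, put $n=h$. Otherwise find by bisection $n\le h$ with $\|\hat\zeta_{n-1}\|<3r\le\|\hat\zeta_n\|$. In both cases $\|\zeta_n\|\le(3+\frac14+e^2)r\le11r$. From now on, sequences are indexed by $0,\dots,n$.

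{\bf Step 2. Regularity of the linearized orbit.} Let $a\in[0,e^{2/h}]$, $m\le k\le n$, and put
\[
\pi_{k,m}(a)=\binom kma^{k-m}|1-a|^m,\qquad s_k(a)=\sum_{j<k}a^j.
\]
If $a\le1$, then $\pi_{k,m}$ is a binomial probability. So $\pi_{k,m}\le1$, and $\pi_{k,m}\le1-a^k$ for $m\ge1$. If $a>1$, then $\sum_m\pi_{k,m}=(2a-1)^k\le a^{2k}\le e^4$, and $\pi_{k,m}\le a^{2k}-a^k\le e^2(a^k-1)$ for $m\ge1$.

Since $|\cD_m(a^k)|=\pi_{k,m}(a)$, we get $\tn\cA\le2e^4$. For $m\ge1$ we have $|1-a|\,|(\cD_ms)_k|=\pi_{k,m}(a)$. Hence $|(\cD_ms)_k|\le e^2s_k(a)\le e^2s_n(a)$ for all $m\ge0$, including at $a=1$ by continuity. The spectral theorem gives
$\tn\zeta\le2e^2\|\zeta_n\|\le165r$.

{\bf Step 3. A reference orbit.} For $\|z\|\le1/2$ let
\[
b(z)=\nabla f(x+z)-Hz=g+N(z),\qquad N(z)=\sum_{q\ge2}\frac1{q!}D^{q+1}f(x)[z,\dots,z].
\]
By Lemma \ref{lem algebra}, a sequence $z$ with $\tn{z-\zeta}\le r$ satisfies $\tn{N(z)}\le2(166r)^2$. Hence $\tn{\cA*N(z)}\le Chr^2\le r$ if $c_0$ is small. So the map $z\mapsto\zeta-\cA*N(z)=-\cA*b(z)$ preserves the set $\{\tn{z-\zeta}\le r\}$. Each entry of the image depends only on earlier entries of the argument, so $n+1$ iterations lead to a fixed point $z$. It satisfies $\tn z\le166r$, $\tn{b(z)}\le1$, $z_0=0$ and
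\begin{equation}\label{eq reference}
z_{k+1}=Az_k-Pb(z_k)=z_k-\nabla f(x+z_k)+(I-P)b(z_k).
\end{equation}

{\bf Step 4. Computing the reference orbit.} Start with $z^{(0)}=0$. Given $z^{(j)}$, compute for each node of Lemma \ref{lem interpolation} a vector $b_i$ within $2^{-\ell}$ of $b(z^{(j)}_{t_i})$. By \eqref{eq fd} this takes two gradients. Apply Lemma \ref{lem powers} to each $b_i$ and set
\[
z_k^{(j+1)}=-\sum_{t<k}\sum_i\phi_i(t)\,b_i^{[k-1-t]}.
\]
We do this for $j=0,\dots,\ell$, at a total cost of $O(\ell^4\sqrt h)$ gradients. Let
\[
E_j=\max_k\|z_k^{(j)}-z_k\|,\qquad F_j=\max_k\Big\|\sum_i\phi_i(k)b_i-b(z_k)\Big\|,
\]
with the vectors $b_i$ of round $j$. Suppose that $E_j\le166r$, as is true for $j=0$. On the ball of radius $332r$, the map $b$ is $664r$-Lipschitz and bounded by $1/2$. Thus $\|b_i\|\le1$, and Lemmas \ref{lem interpolation} and \ref{lem powers} give
\[
F_j\le2^{-\ell}+\ell\,(664rE_j+2^{-\ell}),\qquad E_{j+1}\le e^2hF_j+h\ell2^{-\ell}\le\tfrac12E_j+Ch\ell2^{-\ell}
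\]
if $c_0$ is small. In particular $E_{j+1}\le166r$. It follows that $E_{\ell+1}$ and $F_\ell$ are $O(h\ell2^{-\ell})$.

{\bf Step 5. The output.} We return $y_k=x+z_k^{(\ell+1)}$ for $k\le n$. In the last round $\|(I-P)b_i\|\le2^{-\ell}$, so $\|(I-P)b(z_k)\|\le F_\ell+\ell2^{-\ell}$. The gradient step is $2$-Lipschitz near $x$. By \eqref{eq reference}, the error in each step of $y$ is at most $3E_{\ell+1}+F_\ell+\ell2^{-\ell}\le\eps$. All $y_k$ lie within $200r$ of $x$. If $\|\hat\zeta_n\|\ge3r$, then $\|y_n-x\|\ge3r-r/4-r-E_{\ell+1}\ge r$ and $y$ is an exit. Otherwise $n=h$ and $y$ is a stay.
\end{proof}

\subsection{Negative curvature}

\begin{lemma}\label{lem escape}
Let $w$ be a witness at scale $h$ at the base point $x$. Two $\eps$-orbits of length $4\ell h$ which start at $x$ and at $x+\sigma w$ cannot both remain within distance $\varrho=1/(100\ell h)$ of $x$.
\end{lemma}

\begin{proof}
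Suppose that they do. Their difference satisfies $u_0=\sigma w$, $\|u_k\|\le1$ and $u_{k+1}=Au_k+e_k$ with $\|e_k\|\le2\varrho\|u_k\|+2\eps$.

Let $\lambda=1/(2h)$, and let $\Pi_t$ be the spectral projection onto $\{H\le-t\}$. There is $t\in[\lambda/2,1]$ with $\|\Pi_tw\|\ge\lambda/(3t)$, since otherwise
\[
\lambda\le\int_0^1\|\Pi_tw\|^2\,dt\le\frac\lambda2+\int_{\lambda/2}^\infty\frac{\lambda^2}{9t^2}\,dt<\lambda.
\]
Fix such a $t$, and let $\Pi=\Pi_t$ and $n=\lceil\ell/t\rceil\le4\ell h$. Then $(1+t)^{-n}\le2^{-\ell}$ and $2n\varrho\le0.08\,\lambda/t\le0.16$. Put
\[
M=\max_{k\le n}\frac{\|u_k\|}{(1+t)^k},\qquad\Sigma=\sum_{j<n}\frac{\|e_j\|}{(1+t)^{j+1}}\le2n\varrho M+2n\eps.
\]
We have $0\preceq A\preceq(1+t)I$ on the kernel of $\Pi$, and $A\succeq(1+t)I$ on its range. We solve the recursion forwards from $0$ on the kernel and backwards from $n$ on the range. This gives
\[
(1+t)^{-k}\|(I-\Pi)u_k\|\le\sigma+\Sigma,\qquad(1+t)^{-k}\|\Pi u_k\|\le2^{-\ell}+\Sigma.
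\]
Adding these, $M\le\sigma+2^{-\ell}+4n\eps+0.32M$, so $M\le2\sigma$. The second bound at $k=0$ now reads
\[
\frac{\lambda\sigma}{3t}\le2^{-\ell}+2n\eps+0.16\,\frac{\lambda\sigma}t.
\]
This is false, since $\lambda/t\ge1/(2T)$, $n\le4\ell T$ and $\eps=2^{-\ell/4}\sigma$.
\end{proof}

\subsection{Assembling the orbit}

\begin{proof}[Proof of Theorem \ref{thm upper}]
{\bf Setup.} The algorithm maintains an orbit $y_0=x_0,\dots,y_k$ and a base point. The base point equals $y_k$ plus at most $\ell$ perturbations of length $\sigma$. To \emph{append} a window which starts at the base point, we add all its points except the first to the orbit, and make its last point the new base point. The gradient step is $2$-Lipschitz near $y_k$, so this produces a $\delta'$-orbit with $\delta'=3\ell\sigma\le\delta$. All orbits below, including tentative ones, have length $O(\ell T)$. By Lemma \ref{lem descent} and the choice of $C_0$, they lie in $\cU$. Hence all base points are indeed within $1/2$ of $\cU$.

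{\bf Step 1. One stage.} Let $h_0\le T$ be a power of two and $r=\min\{c_0,10^{-6}\}/(\ell^2h_0)$. All windows in a \emph{stage of scale $h_0$} use the radius $r$. The stage begins with one window of scale $h_0$. If this is an exit or a stay, we append it and the stage ends. Otherwise we have a witness at scale $h=h_0$.

Given a witness $w$ at scale $h\ge2$ at the base point $x$, we build two tentative continuations, from $x$ and from $x+\sigma w$. Each consists of up to $8\ell$ consecutive windows of scale $h/2$. If all these windows were stays, both continuations would have length $4\ell h$ and remain within $\sigma+1600\ell r\le1/(100\ell h)$ of $x$. This contradicts Lemma \ref{lem escape}. So we meet a first window which is not a stay, and we adopt the continuation which leads up to it. If this window is an exit, we append it and the stage ends. Otherwise we have a witness at scale $h/2$, and we repeat.

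There are no witnesses at scale $1$. The stage thus ends after at most $\log_2h_0\le\ell$ repetitions, each of which adds at most one perturbation. Summing geometric series, it adds $O(\ell h_0)$ steps and costs $O(\ell^5\sqrt{h_0})$ gradients.

A stage either is a stay of length $h_0$ or ends with an exit. Over the at most $h_0$ steps of an exit we have $\sum\|\nabla f(y_k)\|\ge r-\ell\sigma-h_0\delta'\ge r/2$. By the Cauchy-Schwarz inequality,
\begin{equation}\label{eq exit}
\sum\|\nabla f(y_k)\|^2\ge\frac{r^2}{4h_0}\ge c\,\ell^{-4}h_0^{-3}.
\end{equation}

{\bf Step 2. The choice of scale.} Start with $h_0=2^{\lfloor\log_2T\rfloor}$. Perform $2\lceil T/h_0\rceil$ stages of scale $h_0$, then halve $h_0$ and continue. Stop as soon as a stage ends with an orbit of length at least $T$, and truncate the orbit to length $T$. Every stage adds at least one step, so we stop at the latest when $h_0=1$.

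Let $h_*$ be the last scale used. The total cost is $O(\ell^5Th_*^{-1/2})$. If $h_*$ is the initial scale, this is $O(\ell^5\sqrt T)$. Otherwise, all stages of scale $h_0=2h_*$ ended before step $T$. Fewer than $T/h_0$ of them were stays, so at least $T/h_0$ ended with an exit. By \eqref{eq exit} and Lemma \ref{lem descent},
\[
f(x_0)-f(y_T)\ge c\,T\ell^{-4}h_*^{-4}-\tfrac12T\delta'^2\ge\tfrac c2\,T\ell^{-4}h_*^{-4}.
\]
Thus $h_*^{-1/2}\le C\ell^{1/2}(\Delta/T)^{1/8}$, and the cost is $O(\ell^6T^{7/8}\Delta^{1/8})$.
\end{proof}

\section{Proof of Theorem \ref{thm lower}: A hard landscape}\label{app lower}

The notation here is independent of Appendix \ref{app upper}. We identify $\CC$ with $\R^2$, write $\top$ for the transpose, and take $T$ sufficiently large.

\begin{proof}
{\bf Step 1. The potential.} Let
\begin{gather*}
n=\lfloor\tfrac14\log_2T\rfloor,\qquad a_j=2^{-j},\qquad\omega_j=2^jn^{-20}T^{-1/2},\qquad\Omega=\omega_n,\\
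m=n^3,\qquad B=m\Omega/10,\qquad G=m^5B,\qquad\varphi=\Omega/2,\qquad\theta=\sqrt\varphi/n.
\end{gather*}
Then $\frac12n^{-20}T^{-1/4}\le\Omega\le T^{-1/4}$ and $G/a_n\le n^{-2}$. Define $b_{n+1}=0$ and $b_j=\sin\omega_j+b_{j+1}/2$. This gives $0\le b_j\le(n-j+1)\omega_j\le\Omega$. Let $\Xi\subseteq[-1,1]$ be the grid of spacing $1/(18T^2)$. The variables are
\begin{itemize}
\item a clock $s\in\R$ and wheels $z_1,\dots,z_n\in\CC$;
\item stabilizers $p_{j,l},q_j\in\CC$ for $1\le j\le n$ and $0\le l\le m$;
\item a conveyor $u(\xi)\in\CC^2$ for $\xi\in\Xi$.
\end{itemize}
We abbreviate
\[
z_0=e^{is},\qquad\psi_j=\frac{z_{j-1}^2}{2a_{j-1}},\qquad w=\frac{z_n}{a_n},\qquad P_j=\sqrt{m+1}\,p_{j,0}.
\]
With a small absolute constant $\beta>0$ to be chosen in Step 3, let $V=V_1+V_2+V_3$, where
\begin{align*}
V_1&=\sum_{j=1}^n\Big[\frac{1-\cos\omega_j}2|z_j|^2+b_j\im(\bar z_j\psi_j)\Big],\\
V_2&=\frac G2\sum_{j=1}^n\sum_{l=1}^m\Big[|p_{j,l}|^2+|p_{j,l-1}|^2-2\re(\bar p_{j,l}\,w\,p_{j,l-1})\Big]\\
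&\qquad+B\sum_{j=1}^n\Big[\frac{|P_j|^2+|q_j|^2}2+2\re(\bar P_jq_j)+\beta\re\big(\bar P_j(z_j-\psi_j)\big)\Big],\\
V_3&=\frac12\sum_{\xi\in\Xi}u(\xi)^*\big(I-A(\xi,w)\big)u(\xi),\qquad
A(\xi,w)=\frac{1-\xi^2/n}{\cos\varphi+\sin\varphi}\begin{pmatrix}1+\theta\xi&\sqrt2\,w\sin\varphi\\ \sqrt2\,\bar w\sin\varphi&1-\theta\xi\end{pmatrix}.
\end{align*}

{\bf Step 2. A rotating orbit.} The potential $V$ is invariant under the isometries $\mathcal R_t$ given by
\begin{gather*}
s\mapsto s+\omega_0t,\qquad z_j\mapsto e^{i\omega_jt}z_j,\qquad q_j\mapsto e^{i\omega_jt}q_j,\\
p_{j,l}\mapsto e^{i(\omega_j+l\Omega)t}p_{j,l},\qquad u\mapsto\diag(e^{i\varphi t},e^{-i\varphi t})u.
\end{gather*}
Let $x_0^\circ$ be the point with $z_j=a_j$ and all other variables zero. Put $x_t^\circ=\mathcal R_tx_0^\circ$ and $F=\omega_0+b_1/2\le(n+1)\omega_0$. We claim that the gradient step for $V-Fs$ maps $x^\circ_t$ to $x^\circ_{t+1}$.

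At $x_t^\circ$ we have $z_j=\psi_j$, so the gradients of $V_2$ and $V_3$ vanish. With $\phi_j=\arg z_j$ we have $\im(\bar z_j\psi_j)=|z_j||\psi_j|\sin(2\phi_{j-1}-\phi_j)$. At $x_t^\circ$ the radial derivatives of these terms vanish, and
\[
\partial_{\phi_j}V_1=-b_ja_j^2+2b_{j+1}a_{j+1}^2=-a_j^2\sin\omega_j,\qquad\partial_sV_1=b_1/2.
\]
So the gradient of $V-Fs$ is $(1-e^{i\omega_j})z_j$ in $z_j$ and $-\omega_0$ in $s$, which proves the claim.

Let $U$ be the linear part of $\mathcal R_1$, $H_k=D^2V(x_k^\circ)$ and $J=U^{-1}(I-H_0)$. By invariance $H_k=U^kH_0U^{-k}$, so
\begin{equation}\label{eq rotating}
(I-H_{k-1})\cdots(I-H_j)=U^kJ^{k-j}U^{-j}.
\end{equation}
Since $V_3$ is quadratic in $u$, the matrix $J$ is block diagonal. It has one block $J_{\rm g}$ for $(s,z,p,q)$ and one block $J(\xi)$ for each $u(\xi)$.

{\bf Step 3. The gear train is stable.} We show that $\|J_{\rm g}^k\|\le2T^2$ for $k\le T$.

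Write $\zeta=(\zeta_s,\zeta_1,\dots,\zeta_n)$ for a perturbation of $(s,z)$, and put $\zeta_0=i\zeta_s$. The linearization of $z_j-\psi_j$ is $(E\zeta)_j=\zeta_j-\zeta_{j-1}$, and $\|E\|\le2$. The kernel of $E$ is spanned by the unit vector $\tau$ in the direction of $\frac d{dt}x^\circ_t|_{t=0}=\omega_0(1,i,\dots,i)$. Since $|\zeta_j-\zeta_0|\le\sqrt n\|E\zeta\|$, we have $\dist(\zeta,\R\tau)\le n\|E\zeta\|$, and therefore
\begin{equation}\label{eq coercive}
\tau\tau^\top+E^\top E\succeq n^{-2}I.
\end{equation}
Differentiating the claim of Step 2 in $t$ gives $J_{\rm g}\tau=\tau$. We remove this neutral direction by setting $J'=J_{\rm g}-B\beta^2\tau\tau^\top$.

The Hessian of $V_1$ at $x_0^\circ$ is banded with entries $O(\Omega)$, so it has norm $O(\Omega)$. Let $Z$ multiply $p_{j,l}$ by $il\Omega$ and annihilate the other variables. Then $U^{-1}=I-Z+O(\Omega)$. As $\|D^2V_2(x_0^\circ)\|+\|Z\|=O(G)$ and $G^2=o(\Omega)$, we obtain
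\begin{equation}\label{eq K}
J'=I-K+O(\Omega),\qquad K=D^2V_2(x_0^\circ)+Z+B\beta^2\tau\tau^\top.
\end{equation}
We claim that
\begin{equation}\label{eq resolvent}
\|(\nu+K)^{-1}\|\le Cn^2/B\qquad\text{for all complex $\nu$ with }\re\nu\ge0.
\end{equation}
Here all matrices are regarded as real matrices, with $i$ acting as the rotation of $\R^2$, and are then complexified.

Write $K=G\mathcal L+W$, where $\mathcal L$ is the Hessian of $\frac12\sum_{j,l}|p_{j,l}-p_{j,l-1}|^2$ and $\|W\|\le CmB$. The non-zero eigenvalues of the path Laplacian $\mathcal L$ are at least $m^{-2}$. On $\ker\mathcal L$ the variables $p_{j,l}$ do not depend on $l$, so $(\zeta,P,q)$ are isometric coordinates there. The mean of $l\Omega$ over $l$ is $5B$. Hence the compression of $W$ to $\ker\mathcal L$ is $BK_0$, where
\[
K_0=\begin{pmatrix}\beta^2\tau\tau^\top&\beta E^\top&0\\ \beta E&1+5i&2\\0&2&1\end{pmatrix}.
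\]
The complex matrix $M=\left(\begin{smallmatrix}1+5i&2\\2&1\end{smallmatrix}\right)$ has eigenvalues $1+i$ and $1+4i$. As a real matrix it has eigenvalues $1\pm i$ and $1\pm4i$, so $(\nu+M)^{-1}$ is bounded on $\re\nu\ge0$. Let $\Theta(\nu)$ be its $(P,P)$-block. The block $\Theta(0)$ is multiplication by $1/(-3+5i)$, whose symmetric part $-\frac3{34}I$ is \emph{negative}. This sign is the source of stability. By continuity there is an absolute constant $\nu_0>0$ such that the Hermitian part of $\Theta(\nu)$ is at most $-\frac1{20}I$ for $|\nu|\le\nu_0$.

The Schur complement of $\nu+K_0$ on the $\zeta$-variables is
\[
\nu+\beta^2\big(\tau\tau^\top-E^\top\Theta(\nu)E\big).
\]
For $|\nu|\le\nu_0$ and $\re\nu\ge0$, its Hermitian part is at least $\beta^2/(20n^2)$ by \eqref{eq coercive}. For $|\nu|\ge\nu_0$ and $\re\nu\ge0$, its inverse has norm at most $2/\nu_0$ if $\beta$ is a sufficiently small absolute constant. Hence $\|(\nu+K_0)^{-1}\|\le Cn^2$ and $\|(\nu+BK_0)^{-1}\|\le Cn^2/B$ on $\re\nu\ge0$.

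The compression of $\nu+K$ to $(\ker\mathcal L)^\perp$ has Hermitian part at least $Gm^{-2}-CmB\ge m^3B/2$. Eliminating this block changes $\nu+BK_0$ by at most $2\|W\|^2/(m^3B)=O(B/n^3)$, which is $o(B/n^2)$. The block inversion formula now gives \eqref{eq resolvent}.

Next let $|1+\nu|\ge1$. If $|\nu|\le2\|K\|=O(G)$, then $\re\nu\ge-|\nu|^2/2\ge-\Omega$, so $\nu$ is within $\Omega$ of the half-plane in \eqref{eq resolvent}. If $|\nu|>2\|K\|$, then $\|(\nu+K)^{-1}\|\le1/\|K\|\le1/B$. Perturbations of size $O(\Omega)$ are harmless in both cases, because $\Omega n^2/B=10/n$. By \eqref{eq K},
\[
\|(\lambda-J')^{-1}\|\le Cn^2/B\le T\qquad\text{for all }|\lambda|\ge1.
\]
Cauchy's formula on the unit circle gives $\|J'^k\|\le T$ for all $k$. Since $J_{\rm g}\tau=\tau$,
\[
J_{\rm g}^k=J'^k+\sum_{j<k}J_{\rm g}^j(J_{\rm g}-J')J'^{\,k-1-j}=J'^k+B\beta^2\sum_{j<k}\tau\tau^\top J'^{\,j},
\]
and thus $\|J_{\rm g}^k\|\le2T^2$ for $k\le T$.

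{\bf Step 4. The conveyor is stable and moves.} For $\xi\in[-1,1]$ we have $J(\xi)=(1-\xi^2/n)\,Y(\theta\xi)$, where
\[
Y(t)=\frac1{\lambda_+}\begin{pmatrix}e^{-i\varphi}&0\\0&e^{i\varphi}\end{pmatrix}\begin{pmatrix}1+t&\sqrt2\sin\varphi\\\sqrt2\sin\varphi&1-t\end{pmatrix},\qquad\lambda_\pm=\cos\varphi\pm\sin\varphi.
\]
The complex matrix $\lambda_+Y(t)$ has trace $2\cos\varphi-2it\sin\varphi$ and determinant $\lambda_+\lambda_--t^2$. So $Y(0)$ has the eigenvalues $1$ and $\lambda_-/\lambda_+\in(0,1-\varphi]$. Differentiating the characteristic equation shows that the first eigenvalue has derivative $-i$ at $t=0$.

As $\varphi\to0$, the matrix $(\lambda_+Y(0)-I)/\varphi$ tends to $\left(\begin{smallmatrix}-i&\sqrt2\\\sqrt2&i\end{smallmatrix}\right)$, which has the distinct eigenvalues $\pm1$. Hence a basis of unit eigenvectors of $Y(0)$ has condition number $O(1)$. In this basis
\[
Y(t)=\diag(1,\lambda_-/\lambda_+)+tY',\qquad\|Y'\|\le C,\qquad Y'_{11}=-i.
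\]
Since $Y'_{11}$ is imaginary, a unit coordinate vector $y$ satisfies
\[
\|Y(t)y\|^2\le1-\varphi|y_2|^2+C|t||y_2|+Ct^2\le1+Ct^2/\varphi.
\]
For $t=\theta\xi$ the right-hand side is $1+C\xi^2/n^2$. Because of the factor $1-\xi^2/n$, every $J(\xi)$ is a contraction in this basis. In particular its powers have norm $O(1)$ in the original basis.

Let $v$ be the first basis vector, $v^\sharp$ the corresponding coordinate functional, and $\Phi(\xi)=v^\sharp J(\xi)^Tv$. Then $\Phi$ is a polynomial with
\begin{equation}\label{eq Phi}
\deg\Phi\le3T,\qquad|\Phi|\le1\text{ on }[-1,1],\qquad\Phi'(0)=-iT\theta.
\end{equation}

{\bf Step 5. Global bounds.} Let $X$ denote all variables except $s$. Along $x_t^\circ$, the quantity $\|X\|^2$ has the constant value $t_0=\sum_{j=1}^na_j^2\le1$. With $\chi(t)=(1+t+t^2/2)e^{-t}=1+O(t^3)$, define
\[
f_0(s,X)=\chi\big(\|X\|^2-t_0\big)\,V(s,X)+F\log\big(1+e^{\sqrt T-s}\big).
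\]
The function $V$ is a polynomial of degree three in $X$ whose coefficients are affine in $\cos2s$ and $\sin2s$. By the Cauchy-Schwarz inequality, its homogeneous parts have norm $O(G/a_n+1/n)=O(1/n)$, regardless of the number of variables. Complexify all real coordinates and consider the tube where the imaginary part has norm at most $10$. There $|V|\le Cn^{-1}(1+\|X\|)^3$, and the cutoff is at most $C(1+\|X\|)^4e^{-\|\re X\|^2}$. So the first term of $f_0$ is $O(1/n)$ on the tube. Cauchy's estimate on polydiscs of radius $10/k$ bounds its $k$-th derivative by $Cn^{-1}(k/10)^k\le Cn^{-1}(k-1)!$.

The derivative of the second term is $-F/(1+e^{s-\sqrt T})$, which is $O(F)$ on the strip $|\im s|\le1$. Hence $f_0$ satisfies \eqref{eq analytic} everywhere with $L=R=1$. At any point with $s=0$ we have $f_0-\inf f_0\le F(\sqrt T+1)+O(1/n)\le1$.

At the points $x_k^\circ$ with $k\le T$, the cutoff changes neither the gradient nor the Hessian. Since $s\le\sqrt T/2$ there, the first two derivatives of the second term differ from those of $-Fs$ by $O(e^{-\sqrt T/2})$. So $x^\circ_0,\dots,x_T^\circ$ is a $T^{-30}$-orbit of $f_0$. By variation of constants, a sensitivity bound $S$ at most doubles if each factor is perturbed by at most $1/(2ST)$. By \eqref{eq rotating} and Steps 3 and 4, this orbit has sensitivity at most $4T^2$.

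Let $x_*$ be obtained from $x_0^\circ$ by setting $u(\xi)=T^{-20}v$ for all $\xi$. Then $\|x_*-x_0^\circ\|=O(T^{-19})$. Lemma \ref{lem shadow} applies with $\rho=O(T^{-17})$ to every $T^{-30}$-orbit of $f_0$ from $x_*$. It shows that the exact orbit from $x_*$ has sensitivity at most $8T^2\le T^3$. It also shows that every such orbit satisfies, after $T$ steps,
\begin{equation}\label{eq endpoint}
T^{20}\,v^\sharp U^{-T}u(\xi)=\Phi(\xi)+O(T^{-7})\qquad\text{for all }\xi\in\Xi.
\end{equation}

{\bf Step 6. Counting queries.} Let $\cX_k$ be the subspace of points for which $u$ is the restriction to $\Xi$ of a $\CC^2$-valued polynomial of degree at most $3k$. The other variables are unrestricted. The gradient of $f_0$ in $u(\xi)$ is a combination of $u(\xi)$ and $A(\xi,w)u(\xi)$ with coefficients independent of $\xi$. Hence $x_*\in\cX_0$ and $\nabla f_0(\cX_k)\subseteq\cX_{k+1}$.

Let $d_0=O(T^2)$ be the number of real variables and $d=d_0+T$. We take $f(x)=f_0(x_*+Q^\top x)$ for a linear isometry $Q:\R^{d_0}\to\R^d$. The first two claims of the theorem hold for every $Q$. Moreover, the map $x\mapsto x_*+Q^\top x$ sends $\delta$-orbits of $f$ to $\delta$-orbits of $f_0$ and does not increase distances.

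Let the algorithm make $N\le T^{7/8}/\log^{11}T$ queries $x^{(1)},\dots,x^{(N)}$ and return $x^{(N+1)}$. We build $Q$ while it runs, starting with an arbitrary isometry on $\cX_0$. When $x^{(k)}$ is submitted, we extend $Q$ isometrically to $\cX_k\cap\cX_{k-1}^\perp$, with values orthogonal to $x^{(1)},\dots,x^{(k)}$. For $k=N+1$ we extend it in this way to all of $\cX_N^\perp$. There is enough room since $N+1\le T$. Then $Q^\top x^{(k)}\in\cX_{k-1}$, and the answer to the $k$-th query depends only on the restriction of $Q$ to $\cX_k$. The construction is therefore consistent, and the output is mapped to a point of $\cX_N$.

Suppose that the third claim fails. By \eqref{eq endpoint} there is then a polynomial $\pi$ of degree at most $3N$ with $|\pi-\Phi|=O(T^{-3})$ on $\Xi$. For a polynomial $p$ of degree at most $k$, the inequalities of Markov and Bernstein state that
\[
\max_{[-1,1]}|p'|\le k^2\max_{[-1,1]}|p|,\qquad|p'(0)|\le k\max_{[-1,1]}|p|.
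\]
By the first inequality and the choice of the grid, $|\pi-\Phi|=O(T^{-3})$ on all of $[-1,1]$. By the second and \eqref{eq Phi},
\[
T\theta=|\Phi'(0)|\le|\pi'(0)|+|(\Phi-\pi)'(0)|\le3N+O(T^{-2}).
\]
Since $\theta\ge\frac12T^{-1/8}n^{-11}$ and $n\le\frac12\log T$, this gives $N\ge\frac18T^{7/8}n^{-11}>T^{7/8}/\log^{11}T$, a contradiction.
\end{proof}

\end{document}
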